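\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Curve}{\mathsf{Curve}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\asg}{\mathsf{z}}
\newcommand{\pre}[1]{\langle #1\rangle}

\begin{document}
\title{A superquadratic lower bound for Frege proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a superquadratic lower bound on the size of Frege proofs, with no restriction on the depth of the lines or the shape of the proof. For an absolute constant $\varepsilon>0$, we give explicit unsatisfiable $4$-CNF formulas with $N$ clauses whose refutations have size at least $N^{2+\varepsilon}$ in every Frege system over $\neg,\wedge,\vee,\to$. The best bound previously known was $\Omega(N^2)$.

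The proof treats lines differently according to their size. We show that a line of size $N^{2-\delta}$ depends on only a few places of a randomly planted configuration. A short proof has few larger lines, and we evaluate all of them at once by gluing together different assignments.
\end{abstract}

\tableofcontents

\section{Introduction}

Frege systems derive arbitrary propositional formulas using finitely many axiom schemes and rules. Cook and Reckhow~\cite{CR79} showed that all such systems are polynomially equivalent, and proposed lower bounds for them as a step towards $\mathsf{NP}\neq\mathsf{coNP}$.

Most progress since then has come from restricting the lines. For constant depth, Ajtai~\cite{Ajt94} proved a superpolynomial lower bound and \cite{PBI93,KPW95} proved exponential ones. H{\aa}stad~\cite{Has21} reached almost logarithmic depth, and a recent preprint~\cite{ACp26} treats constant depth with modular gates. Pitassi, Ramakrishnan and Tan~\cite{PRT21} began the study of tradeoffs between the size of the lines and their number in small-depth proofs, and H{\aa}stad and Risse~\cite{HR22} proved the tradeoff conjectured there. For unrestricted depth, de Rezende, Engstr\"om, Ghannane and Risse~\cite{REGR26} gave superpolynomial bounds for tree-like proofs whose lines are smaller than the formula being refuted.

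For Frege proofs with no restrictions the record has been $\Omega(N^2)$ for over thirty years~\cite{Kra95,Bus95}; see also the discussion in~\cite{PRT21}. That bound holds for deeply nested tautologies such as $\neg\neg\cdots\neg 1$. A proof has to take each subformula apart, and the sizes of the subformulas add up to $\Omega(N^2)$. This argument cannot go beyond $N^2$, and for refutations of CNFs of bounded width it gives only a linear bound.

\paragraph{Our main result.} We improve the exponent.

\begin{theorem}\label{thm:main}
There are an absolute constant $\varepsilon>0$ and an explicit infinite family of unsatisfiable $4$-CNF formulas with the following property. In any Frege system over $\neg,\wedge,\vee,\to,0,1$, every refutation of a sufficiently large member of the family, with $N$ clauses, has size at least
\[ N^{2+\varepsilon}. \]
\end{theorem}

Refutations may be dag-like. The same bound follows for proofs of the negated formulas, since the conjunction of the clauses can be derived from them in size $O(N^2)$. We have not optimized the constant, and the proof gives $\varepsilon=10^{-23}$. It does not cover languages with a parity connective, and it gives no superlinear bound on the number of lines.

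\paragraph{Line size and the number of lines.} As in~\cite{PRT21}, it pays to keep these two quantities apart. Call a line \emph{light} if its size is at most $N^{2-\delta}$, and \emph{heavy} otherwise. A proof of size $N^{2+\varepsilon}$ may have very many light lines, but each has low average sensitivity, by the phenomenon behind Khrapchenko's bound~\cite{Khr71}. Heavy lines have no such weakness, but there are only $N^{\varepsilon+\delta}$ of them. We use no superquadratic formula lower bound, such as those of~\cite{And87,Has98}.

Our formula describes a table $P$ of a low-degree polynomial, and a linked data structure. The structure encodes a low-degree curve $\gamma$, and asserts values for $P$ along $\gamma$ that no such polynomial can have. The points of $\gamma$ are stored many pointers apart from one another, and any few of them are independent. This is the property of curves used in the random self-reduction of polynomials~\cite{BF90}. Pointers are checked by routing networks, as in~\cite{PS94}, which keeps the formula nearly linear in the size of the memory.

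\paragraph{Evaluations for lines of unrestricted depth.} In the spirit of $k$-evaluations~\cite{PBI93,KPW95}, we assign truth values to formulas so that the clauses are true and the rules are sound. Two lemmas take the place of the switching lemma.

The \emph{locality lemma} deals with light formulas. We hide the contradictory structure among many harmless ones, and show that the value of a light formula, suitably defined, depends on at most four places of the structure besides its root. The definition takes recursive majorities over the places where the structure could be cut off. The idea that low sensitivity prevents a formula from following a long path is reminiscent of Rossman's work on connectivity~\cite{Ros14}.

The heavy lines can combine these local values, and together they may see the whole structure. The \emph{amalgamation lemma} deals with them. It shows that a limited amount of information about $P$, each part of which depends on few points of $\gamma$, is locally consistent with the asserted values. Its proof is a finite form of the Aldous--Hoover representation of exchangeable arrays~\cite{Ald81,Hoo79}, using the conditioning method of~\cite{BRS11,RT12}.

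\section{Definitions}

\subsection{Frege systems}

Formulas are built from variables and the constants $0,1$ with $\neg$ and binary $\wedge,\vee$. We read $\phi\to\psi$ as $\neg\phi\vee\psi$. We write $|\phi|$ for the number of occurrences of variables in $\phi$. A Frege system is a finite set of sound schematic rules, where an axiom scheme is a rule without premises. A \emph{refutation} of a CNF is a sequence of lines $L_1,L_2,\ldots$ ending in $0$, each of which is a clause or follows from earlier lines by an instance of a rule. Its \emph{size} is its total number of symbols. Variables that do not occur in the CNF may be replaced by $0$.

Fix a Frege system. Let $c$ bound the heights of the formulas in its rules and of clauses of width $4$. Let $\Top(L)$ be the set of subformulas at distance at most $c$ from the root of $L$. A map $\val$ from formulas to bits \emph{respects} $L$ if it is defined on $\Top(L)$, gives the constants their values, and commutes with each connective at distance less than $c$ from the root.

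\begin{fact}\label{fact:sound}
If $\val$ respects the premises and the conclusion of an inference, and gives the premises value $1$, then it gives the conclusion value $1$.
\end{fact}

To see this, give each variable of the rule the value of the formula substituted for it, and use the soundness of the rule.

\subsection{Parameters and asymptotic conventions}

Let $B$ be a large power of $4$, let $\F$ be the field with $q=B^4$ elements, and let $n=q^B$. Logarithms are to base $2$. We identify $\F^B$ with $\{0,1\}^{\log n}$. Both $B$ and $q$ are polylogarithmic in $n$, and $q^{\sqrt B}=n^{o(1)}$. Set
\[ \eta=10^{-22},\qquad T=\lceil n^{1-\eta}\rceil,\qquad w=\log^* n. \]
A quantity is \emph{small} if it is bounded by a constant number of iterated exponentials of $w$. Small quantities are $o(\log\log n)$, and in particular are $o(\sqrt B)$. A probability is \emph{negligible} if it is $n^{-\omega(1)}$. Our estimates are uniform once the small bounds in question are fixed, so we may take unions of polynomially many negligible events.

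\section{Our Instances and Random Assignments}

\subsection{Tables and curves}

A \emph{table} is a polynomial $P:\F^B\to\F$ of degree less than $B^2$ in each variable. A \emph{curve} is a tuple $\gamma=(\gamma_1,\ldots,\gamma_B)$ of univariate polynomials of degree less than $\sqrt B$. For $i\in\F$ we call $x_i=\gamma(i)$ an \emph{address}, with \emph{coordinates} $x_{i\beta}=\gamma_\beta(i)$, and we call $\gamma_\beta$ a \emph{column}. The addresses of a uniformly random curve are uniform and $\sqrt B$-wise independent.

Let $v_0=1$, and $v_i=0$ for $i\in\F\setminus\{0\}$. The polynomial $P\circ\gamma$ has degree less than $q-1$, so its values sum to zero. Therefore
\begin{equation}\label{eq:contra}
\text{no table and curve satisfy } P(x_i)=v_i \text{ for all } i\in\F .
\end{equation}

A \emph{slice} of $\F^B$ is obtained by fixing at most $\sqrt B$ coordinates. A table is \emph{balanced} if it takes each value on at least a $1/(2q)$ fraction of each slice. There are $n^{o(1)}$ slices, each of size $n^{1-o(1)}$, and the entries of a random table are pairwise independent. By Chebyshev's inequality, a random table is balanced with probability $1-n^{-1+o(1)}$.

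\subsection{The pattern}

A \emph{spider} is a tree formed by paths of length $B$, its \emph{legs}, joined at a center. Let $H_1$ be the spider with one leg for each $i\in\F$, and $H_2$ the spider with one leg for each $\beta\in[B]$. The \emph{pattern} is $H=H_1\times H_2$. An \emph{arc} of $H$ moves one coordinate one step away from its center. The distance between two vertices is the larger of their distances in $H_1$ and in $H_2$. We write $N_r(Q)$ for the set of vertices within distance $r$ of a vertex or set $Q$.

The \emph{root} is (center, center). The \emph{exit} $e_i$ is (tip $i$, center), and the \emph{hub} $g_\beta$ is (center, tip $\beta$). A \emph{record} for a vertex $a$ has the following fields:
\begin{itemize}[nosep]
\item a \emph{name} in $\F^B$ for each vertex at distance $1$ from $a$;
\item a \emph{flag} $f_i\in\{0,1\}$, if $a$ is on the directed path from the root to $e_i$;
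\item a coordinate $x_{i\beta}\in\F$, if $a$ is on the directed path from $e_i$ or from $g_\beta$ to (tip $i$, tip $\beta$).
\end{itemize}
Thus an exit stores a whole address and a hub stores a whole column. A ball in $H$ is a product of two balls in spiders, and a ball of small radius in a spider cannot contain both the center and a tip. This gives the following.

\begin{fact}\label{fact:ball}
Consider a ball of small radius in $H$. If it contains an exit $e_i$, then apart from names it stores only $f_i$ and $x_i$. Otherwise, apart from names it stores only flags, or only coordinates from one column. It stores more than one flag only if it contains the root.
\end{fact}

\subsection{The formula}

For each vertex $a$ and each $d\in\F^B$ there is a \emph{cell} $(a,d)$. Each arc leaving $a$ has its own butterfly network, and an exit has one more network, leading to the table. Each of these networks has layers $0,\ldots,\log n$ of nodes labeled by $\F^B$, and layer $0$ consists of the cells of $a$. Every node has variables for an activity bit and for a record for $a$. In the network of an arc $a\to a'$, the \emph{destination} of a record is its name for $a'$. In a network leading to the table, the destination is the address. There are also variables for the values of a function $P:\F^B\to\F$.

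\begin{definition}
The formula $\Curve_n$ asserts the following.
\begin{enumerate}[nosep]
\item (Root) The cell $(\text{root},0)$ is active and all its flags are $1$.
\item (Routing) An active node in layer $j-1$ passes its activity and its record to a node in layer $j$. The label of that node is obtained by replacing the $j$th bit by that of the destination.
\item (Delivery) If node $d$ in the last layer for $a\to a'$ is active, then the cell $(a',d)$ is active and agrees with it on their common fields.
\item (Lookup) If node $x$ in the last layer from $e_i$ to the table is active and has $f_i=1$, then $P(x)=v_i$.
\item (Hubs) The coordinates in an active cell of a hub are the values of a polynomial of degree less than $\sqrt B$.
\item (Table) $P$ has degree less than $B^2$ on each axis-parallel line.
\end{enumerate}
Items 1--4 are written bit by bit as clauses of width at most $4$. Each condition in items 5 and 6 is checked by its own circuit of polylogarithmic size and fan-in two, with a variable for each gate. In item 5 these variables belong to the cell, and each clause includes the negated activity bit.
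\end{definition}

This is a $4$-CNF with $N=n(\log n)^{O(1)}$ clauses.

\begin{lemma}
$\Curve_n$ is unsatisfiable.
\end{lemma}
\begin{proof}
Given a satisfying assignment, start at the cell $(\text{root},0)$ and follow names along arcs. This selects one active cell for each vertex. Indeed, if two arcs enter a vertex, they close a square whose first corner stores a name for that vertex and passes it along both sides. By delivery, the selected cells agree on all flags and coordinates. The hubs then define a curve, and the lookups contradict~\eqref{eq:contra}.
\end{proof}

\subsection{Copies, backgrounds and worlds}

A \emph{copy} consists of a name $d_a\in\F^B$ for each vertex, a curve, and values for the flags. It determines a record for each vertex. The \emph{patch} of $a$ consists of the cell $(a,d_a)$ and the nodes on the routes leaving it, all active and holding this record, with the correct gate values if $a$ is a hub. To \emph{add} a patch to an assignment is to set to $1$ the variables that are $1$ in the patch. Two patches or copies \emph{overlap} if they share a node. Patches of different vertices of $H$ never overlap.

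Fix a table $P$. We use two distributions on copies.
\begin{itemize}[nosep]
\item A \emph{generic copy} has independent uniform names and a uniform curve. One index $i$ is chosen uniformly, and $f_i=1$ if and only if $P(x_i)=v_i$. All other flags are $0$.
\item The \emph{special copy} has root name $0$, independent uniform names elsewhere, a uniform curve, and all flags equal to $1$.
\end{itemize}
A generic copy occupies any given node with probability $1/n$.

The \emph{soup} consists of $T$ independent generic copies, each with a fair coin. The \emph{background} is $P$ together with the soup. It defines an assignment: write $P$ and the gate values of item 6, set everything else to $0$, and add all patches of each soup copy that has coin $1$ and overlaps no other soup copy. This assignment satisfies items 2--6.

A \emph{world} consists of a background, the special copy, and a constant number of further generic copies, all independent given $P$. The further copies are needed only in Section~\ref{sec:locality}. Let $G$ be the disjoint union of one pattern for the special copy and one for each further copy. Different patterns are at infinite distance. From now on $o$ denotes the root of the special copy.

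The \emph{view} of a set $U\subseteq G$ consists of the names and records of its vertices. A \emph{region} is a union of a small number of balls of small radius. An exit $e_i$ is \emph{wrong} if $f_i=1$ and $P(x_i)\neq v_i$. A set $\Omega\subseteq G$ is \emph{clean} if it contains no wrong exit and its patches overlap neither one another nor any soup copy.

\section{Local evaluations}\label{sec:eval}

Adding a clean part of the special copy, including $o$, to the background falsifies clauses only along the boundary of that part. We now define truth values that disregard the boundary.

A \emph{profile} is a function $\theta$ on $G$ which, on each pattern, is either integer-valued and $1$-Lipschitz, or identically $+\infty$, or identically $-\infty$. Let $\asg[\theta]$ be the background assignment with the patches of all vertices $a$ with $\theta(a)\ge0$ added. For $Q\subseteq G$ and radii $\vec r$, define the profile
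\[ \theta_{Q,\vec r}(b)=\max_{a\in Q\cup\{o\}}\big(r_a-\dist(a,b)\big). \]
A vertex $a$ contributes $-\infty$ outside its own pattern. We write $\theta_{Q,r}$ if all radii equal $r$.

\subsection{The value of a formula}

Let $D_0=2$ and $D_\ell=n^{1-2\eta}\sqrt{D_{\ell-1}}$. The exponents converge to $2-4\eta$, so there is a constant $\ell^*$ with $D_{\ell^*}>n^{2-10\eta}$. Let $R_0=3$, and for $1\le\ell\le\ell^*$ define the small numbers
\[ k_\ell=wR_{\ell-1},\qquad \rho_\ell=10k_\ell R_{\ell-1},\qquad W_\ell=2k_\ell\,30^{k_\ell}\rho_\ell,\qquad R_\ell=10W_\ell. \]
For $|\phi|<D_\ell$ we define a bit $[\phi]_\ell(\theta)$ by induction on the \emph{level} $\ell$. At level $0$ it is the truth value of $\phi$ under $\asg[\theta]$.

For $\ell\ge1$ let $D=D_{\ell-1}$. We first define an auxiliary bit $\pre{\phi}_\ell(\theta)$ and a list of \emph{pieces} of $\phi$, in the manner of Spira's decomposition~\cite{Spi71}. If $|\phi|<D$, then $\phi$ is its own only piece and $\pre{\phi}_\ell=[\phi]_{\ell-1}$. Otherwise the subformulas $\psi$ with $\lfloor|\psi|/D\rfloor=\lfloor|\phi|/D\rfloor$ form a path from the root. The lowest of them, the \emph{core}, has the form $\psi_1\circ\psi_2$ with $\circ\in\{\wedge,\vee\}$. Write $\phi=C(\psi_1\circ\psi_2)$, where the context $C$ has fewer than $D$ occurrences of variables. The pieces of $\phi$ are $C(0)$, $C(1)$, and the pieces of $\psi_1$ and $\psi_2$. Set
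\[ \pre{\phi}_\ell=\Maj\big(b,\ [C(0)]_{\ell-1},\ [C(1)]_{\ell-1}\big), \]
where $b$ is $\pre{\psi_1}_\ell\circ\pre{\psi_2}_\ell$, negated if the core lies below an odd number of negations. In both cases, define
\[ [\phi]_\ell(\theta)=\Maj\big(\pre{\phi}_\ell(\theta+u)\ :\ -W_\ell\le u\le W_\ell\big). \]

If $\lfloor|\phi|/D\rfloor=j\ge1$, then by induction on $j$ the recursion meets at most $2j-1$ cores. So $\phi$ has $O(D_\ell/D_{\ell-1})$ pieces, each of size less than $D_{\ell-1}$. Writing $\sigma(\psi)=\sqrt{|\psi|}/T$, we obtain
\begin{equation}\label{eq:pieces}
\sum_{\psi\text{ a piece of }\phi}\sigma(\psi)=O(n^{-\eta}).
\end{equation}

The expression $\Maj(b,y,z)=(b\wedge(y\vee z))\vee(y\wedge z)$ reads $b$ only once. Hence each level increases formula size by only a small factor, and we have the following.

\begin{fact}\label{fact:formula}
The bit $[\phi]_\ell(\theta)$ is computed by a fixed formula of size at most $n^{o(1)}|\phi|$ from the bits of the assignments $\asg[\theta+u]$ with $|u|\le R_\ell$. The same holds for $\pre{\phi}_\ell(\theta)$, with $|u|\le R_{\ell-1}$.
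\end{fact}

\subsection{Witnesses and sites}

Next we identify the places on which a value depends.

\begin{definition}[Witnesses]
A \emph{candidate} of level $\ell\ge1$ is a pair $(Q,\rho)$ such that $Q\subseteq G\setminus\{o\}$, $1\le|Q|\le k_\ell$, $\rho_\ell\le\rho\le30^{k_\ell}\rho_\ell$, and the vertices of $Q\cup\{o\}$ are pairwise more than $10\rho$ apart. Its \emph{centers} are the elements of $Q$ and its \emph{domain} is $N_{3\rho}(Q\cup\{o\})$. It is a \emph{witness} for $\phi$ if its domain is clean and
\begin{equation}\label{eq:witness}
\bigoplus_{J\subseteq Q}\pre{\phi}_\ell(\theta_{J,\vec r})=1\qquad\text{for all integer radii }\vec r\in[\rho,2\rho]^{Q\cup\{o\}} .
\end{equation}
A candidate of level $0$ is a vertex $a$ with $\dist(a,o)\ge3$. Its center is $a$ and its domain is $\{a\}$. It is a witness for $\phi$ if $\{a\}$ is clean and the variable of $\phi$ belongs to a node of the patch of $a$.

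A \emph{site} of $\phi$ is a center of a witness for $\phi$. It is an \emph{$\Omega$-site} if it is a center of a witness whose domain lies in $\Omega$.
\end{definition}

There are $n^{o(1)}$ candidates. At level $\ell$ each has at most $R_\ell$ centers, and its domain consists of balls of radius at most $R_\ell$. Whether it is a witness is determined by the background and the view of its domain. Formulas without variables have no witnesses.

\begin{definition}[Tame formulas]
Every formula of size less than $D_0$ is \emph{tame} at level $0$. A formula is tame at level $\ell\ge1$ if its pieces are tame at level $\ell-1$, and all their level-$(\ell-1)$ sites lie in $N_{3R_{\ell-1}}(\mathcal C)$ for one set $\mathcal C\ni o$ of at most $k_\ell$ vertices.
\end{definition}

Given a clean set $\Omega$, a profile is \emph{admissible} at level $\ell$ if $\theta(o)\ge R_\ell$ and $\theta\le-R_\ell$ outside $\Omega$. A statement holds at \emph{most shifts} of $\theta$ if it holds at $\theta+u$ for all but a small number of those integers $u$ for which $\theta+u$ is admissible. This small number will depend only on $n$ and $\ell$.

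\begin{lemma}[Sites determine the value]\label{lem:determine}
Let $\Omega$ be clean and let $\phi$ be tame at level $\ell$.
\begin{enumerate}[label=(\alph*),nosep]
\item Let $\theta,\theta'$ be admissible. Suppose that at each $\Omega$-site of $\phi$ they are both at least $R_\ell$ or both at most $-R_\ell$. Then $[\phi]_\ell(\theta)=[\phi]_\ell(\theta')$.
\item If $\ell\ge1$, then $[\phi]_\ell=\pre{\phi}_\ell$ at most shifts of any profile.
\end{enumerate}
\end{lemma}

\begin{proof}
At level $0$, both assignments add all patches within distance $2$ of $o$ and none outside $\Omega$. Any other patch that contains the variable of $\phi$ belongs to an $\Omega$-site. This proves (a).

Let $\ell\ge1$, $R=R_{\ell-1}$ and $k=k_\ell$. Take $\mathcal C$ from the definition of tameness and set $\rho=\rho_\ell$. While two vertices of $\mathcal C$ are within distance $10\rho$, delete one of them other than $o$ and multiply $\rho$ by $30$. At the end $\rho\le30^k\rho_\ell$, the vertices of $\mathcal C$ are more than $10\rho$ apart, and every site of every piece is within $\rho/2$ of $\mathcal C$.

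Call $a\in\mathcal C$ \emph{usable} if $N_{3\rho}(a)\subseteq\Omega$. We may assume that an admissible profile exists, and then $o$ is usable. Let $J$ be a set of usable vertices other than $o$, and take any radii in $[\rho,2\rho]$. The profile $\theta_{J,\vec r}$ is admissible at level $\ell-1$. It is at least $R$ on the sites of pieces near $J\cup\{o\}$, and at most $-R$ on the other sites of pieces. By induction, $\pre{\phi}_\ell(\theta_{J,\vec r})$ is a bit $g(J)$ that does not depend on the radii.

Write $g$ as a multilinear polynomial over $\F_2$. The coefficient of a nonempty monomial $Q$ is the sum in~\eqref{eq:witness}, so each such monomial of $g$ gives a witness $(Q,\rho)$ with domain in $\Omega$. Thus $g$ depends only on vertices that are $\Omega$-sites of $\phi$.

Now let $\theta$ be admissible at level $\ell$ and let $|u|\le W_\ell$. Then $\theta+u$ is admissible at level $\ell-1$. It is at least $\rho$ at $o$ and at most $-\rho$ at every unusable vertex of $\mathcal C$. If $|\theta(a)+u|\ge\rho$ for all $a\in\mathcal C$, then induction gives
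\begin{equation}\label{eq:status}
\pre{\phi}_\ell(\theta+u)=g\big(\{a\in\mathcal C\setminus\{o\}:\theta(a)+u>0\}\big).
\end{equation}
This excludes fewer than $2\rho k\le W_\ell$ of the $2W_\ell+1$ values of $u$. Under the hypothesis of (a), the sign of $\theta(a)+u$ at an $\Omega$-site does not depend on $u$ and is the same for $\theta'$. So the two majorities agree.

For (b), note that if $|\theta(a)|\ge W_\ell+\rho$ for all $a\in\mathcal C$, then by~\eqref{eq:status} all terms of the majority equal $\pre{\phi}_\ell(\theta)$. At most $2k(W_\ell+\rho)$ shifts of a profile fail this condition.
\end{proof}

\begin{lemma}[Connectives and clauses]\label{lem:gates}
Let $\Omega$ be clean, in a world with no further copies, and let $\theta$ be a profile.
\begin{enumerate}[label=(\alph*),nosep]
\item If $\phi_1$, $\phi_2$ and $\phi_1\circ\phi_2$ are tame at level $\ell$, then $[\phi_1\circ\phi_2]_\ell=[\phi_1]_\ell\circ[\phi_2]_\ell$ at most shifts of $\theta$. The same holds for negation.
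\item If $\phi$ is a clause of $\Curve_n$ and all its subformulas are tame at level $\ell$, then $[\phi]_\ell=1$ at most shifts of $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Level $0$ is clear. For $\ell\ge1$, by Lemma~\ref{lem:determine}(b) it suffices to prove the identity for $\pre{\cdot}_\ell$. Let $\phi=\phi_1\circ\phi_2$. If $|\phi|<D_{\ell-1}$, this is the induction hypothesis. If $\phi$ is its own core, it holds because $\Maj(b,0,1)=b$.

Otherwise the core of $\phi$ is that of one argument, say $\phi_1$. Then $|\phi_2|<D_{\ell-1}$, and the contexts satisfy $C=C_1\circ\phi_2$. By induction, $[C(y)]_{\ell-1}=[C_1(y)]_{\ell-1}\circ[\phi_2]_{\ell-1}$ for $y=0,1$ at most shifts. The claim follows from
\[ \Maj(b,y_0\circ z,y_1\circ z)=\Maj(b,y_0,y_1)\circ z. \]
Negation is handled in the same way, using $\Maj(\neg b,\neg y_0,\neg y_1)=\neg\Maj(b,y_0,y_1)$.

(b) Apply Lemma~\ref{lem:determine}(b) repeatedly to the variables, and (a) to the connectives. At most shifts, $[\phi]_\ell(\theta+u)$ is then the truth value of $\phi$ under $\asg[\theta+u]$. The added patches are clean and include that of $o$. So the clause can be false only if it is a delivery clause for an arc $a\to a'$ where $a$ is added and $a'$ is not. This forces $\theta(a)+u=0$.
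\end{proof}

\subsection{The two main lemmas}

We now state the two lemmas on which the proof rests. They are proved in Sections~\ref{sec:locality} and~\ref{sec:amalgam}.

\begin{lemma}[Locality]\label{lem:locality}
Fix a balanced table, a level $\ell\le\ell^*$, and a formula $\phi$ with $|\phi|<D_\ell$. In a random world the following hold.
\begin{enumerate}[label=(\alph*),nosep]
\item $\phi$ is tame at level $\ell$, except with negligible probability.
\item Fix a candidate and one of its centers $a$. Let $U$ be a region that contains all balls of the domain other than the one around $a$, and is at distance at least $3$ from that ball. Condition on the background and the view of $U$. Except with negligible probability over this conditioning, the candidate is a witness for $\phi$ with conditional probability at most $n^{o(1)}\sigma(\phi)$.
\item A candidate with at least three centers is a witness for $\phi$ with probability at most $n^{o(1)}\sigma(\phi)^3$.
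\end{enumerate}
\end{lemma}

A \emph{chain} is a sequence of level-$\ell$ witnesses, each of which has a center at distance more than $3R_\ell$ from $o$ and from all centers of the earlier ones. If a chain of witnesses for a family of formulas cannot be extended, then every site of the family is within $3R_\ell$ of $o$ or of a center of the chain.

\begin{corollary}\label{cor:chain}
Assume Lemma~\ref{lem:locality}(b) at level $\ell$. Let $\mathcal F$ be a family of polynomially many formulas of size less than $D_\ell$, and let $j\le w$. Up to a negligible term, the witnesses for $\mathcal F$ contain a chain of length $j$ with probability at most $\big(n^{o(1)}\sum_{\phi\in\mathcal F}\sigma(\phi)\big)^j$.
\end{corollary}

\begin{proof}
Fix the candidates and formulas of a chain and expose the domains in order. At each step apply (b) to the distant center, with $U$ the union of the earlier domains and the rest of the current one. The probability that all $j$ are witnesses and that no conditioning is exceptional is at most the product of the bounds. Now sum over chains. There are only $n^{o(1)}$ choices of a region $U$ and a candidate here, so the exceptional events have negligible total probability.
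\end{proof}

For $A\subseteq\F$ we write $x_A=(x_i)_{i\in A}$. Let $\alpha=17^{-17}$, so that $11\eta<\alpha$.

\begin{lemma}[Amalgamation]\label{lem:amalgam}
Let $X$ be a finite random variable that determines a uniformly distributed table $P_X$, and let $\gamma$ be an independent uniform curve. For each $A\subseteq\F$ with $|A|\le16$, let $\Phi_A(X,x_A)$ be a function with at most $n^\alpha$ output bits. Let $\mathcal G$ be a set of pairs $(X,\gamma)$ of probability $1-n^{-\Omega(1)}$. Then there are a curve $\gamma$ and outcomes $X_A$, one for each $|A|\le16$, such that:
\begin{enumerate}[label=(\roman*),nosep]
\item $(X_A,\gamma)\in\mathcal G$;
\item $P_{X_A}(x_i)=v_i$ for all $i\in A$;
\item $\Phi_A(X_{A'},x_A)=\Phi_A(X_A,x_A)$ whenever $A\subseteq A'$.
\end{enumerate}
\end{lemma}

\section{Proof of Theorem~\ref{thm:main}}

Suppose that $\Curve_n$ has a refutation of size at most $n^{2+\eta}$. We derive a contradiction for large $n$. As $N=n^{1+o(1)}$, this proves the theorem for any $\varepsilon<\eta$.

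Call a formula \emph{light} if $|\phi|\le n^{2-10\eta}$, and \emph{heavy} otherwise. There are at most $n^{11\eta}$ heavy lines. Let $\mathcal L$ be the set of light formulas that lie in $\Top(L)$ for some line $L$. Their sizes sum to $O(n^{2+\eta})$, so
\begin{equation}\label{eq:light}
\max_{\phi\in\mathcal L}\sigma(\phi)\le n^{-4\eta},\qquad
\sum_{\phi\in\mathcal L}\sigma(\phi)^3\le\frac{n^{1-5\eta}\cdot O(n^{2+\eta})}{T^3}=O(n^{-\eta}).
\end{equation}
In this section worlds have no further copies and everything is at level $\ell^*$. Write $R=R_{\ell^*}$, $[\cdot]=[\cdot]_{\ell^*}$ and $Q^+=Q\cup\{o\}$. A world is a pair $(X,\gamma)$. Here $\gamma$ is the curve of the special copy, and $X$ consists of a uniform table, the soup, and the names of the special copy.

\subsection{The first false line}

For $|Q|\le4$ let $F_\phi(Q)=[\phi](\theta_{Q,4R})$. For $4R\le r\le\infty$, let $K_r(Q)$ be the set of indices $j$ of light lines such that
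\begin{itemize}[nosep]
\item $F_{L_j}(Q)=0$, and
\item every witness for $L_j$ with all its centers in $N_r(Q^+)$ has all its centers in $N_{3R}(Q^+)$.
\end{itemize}
These sets shrink as $r$ grows, and they all contain the index of the last line. The set $K_r(Q)$ is determined by the background and the view of $N_{r+R}(Q^+)$. Put $r^*=4R(w+1)$ and $\tau(Q)=\min K_{r^*}(Q)$.

Call a world \emph{good} if:
\begin{enumerate}[label=(G\arabic*),nosep]
\item the special copy overlaps no soup copy;
\item every formula in $\mathcal L$ is tame;
\item no formula in $\mathcal L$ has a witness with more than two centers, or a chain of three witnesses;
\item $\tau(Q)\in K_\infty(Q)$ for all $|Q|\le4$.
\end{enumerate}

\begin{lemma}\label{lem:good}
A random world is good with probability $1-n^{-\Omega(1)}$.
\end{lemma}

\begin{proof}
We may fix a balanced table. (G1) fails with probability at most $n^{o(1)}T/n$. (G2) follows from Lemma~\ref{lem:locality}(a). (G3) follows from~\eqref{eq:light}, by Lemma~\ref{lem:locality}(c) and Corollary~\ref{cor:chain} applied to each formula separately.

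For (G4), fix $Q$ and $4R\le r\le r^*$. Condition on the background and the view of $N_{r+R}(Q^+)$, which fixes $K_r(Q)$. Say that a line \emph{escapes} if it has a site outside $N_{r+4R}(Q^+)$. By Lemma~\ref{lem:locality}(b), except with negligible probability over the conditioning, each light line escapes with probability at most $n^{-4\eta+o(1)}$. Apply Markov's inequality to the first $2^j$ elements of $K_r(Q)$, for each $j$. With probability $1-n^{-2\eta}$, at most an $n^{-\eta}$ fraction of every initial segment of $K_r(Q)$ escapes. Take a union bound over the $n^{o(1)}$ pairs $(Q,r)$.

Let $z_r$ be the number of elements of $K_r(Q)$ smaller than $\min K_\infty(Q)$. Every element of $K_{r+4R}(Q)\setminus K_\infty(Q)$ escapes, so $z_{r+4R}\le n^{-\eta}z_r$. Hence $z_{r^*}\le n^{3-\eta w}<1$, which is (G4).
\end{proof}

\subsection{Obtaining an evaluation}

For an index $t$, consider the line $L_t$, the heavy lines, and the premises of all these lines. Let $\mathcal M_t$ be a list of the light formulas in $\Top(L)$ for these lines $L$. It has $O(n^{11\eta})$ entries. A \emph{query} about a world asks, for some $|Q|\le4$, one of the following:
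\begin{itemize}[nosep]
\item the index $\tau(Q)$;
\item the bit $F_\phi(Q')$, where $|Q'|\le4$ and $\phi$ is the entry in a given position of $\mathcal M_{\tau(Q)}$;
\item whether a given candidate with at most two centers is a witness for such a $\phi$.
\end{itemize}
The \emph{scope} of a query is $N_{r^*+R}(Q^+)$, together with $N_{5R}(Q'^+)$ in the second case and the domain of the candidate in the third. The answer is determined by the background and the view of the scope.

Suppose that all exits in the scope have indices in $A$. By Fact~\ref{fact:ball}, the answer is then determined by $X$, by $x_A$, and by at most eight columns of $\gamma$. Let $\Phi_A(X,x_A)$ list the answers to all such queries, for all values of those columns that are consistent with $x_A$. A column has $q^{\sqrt B}=n^{o(1)}$ values, so the list has $n^{11\eta+o(1)}\le n^\alpha$ bits.

Apply Lemma~\ref{lem:amalgam}, with $\mathcal G$ the set of good worlds. We obtain good worlds $\mathcal W_A=(X_A,\gamma)$ for $|A|\le16$. In $\mathcal W_A$, every set of vertices whose exits have indices in $A$ is clean, by (ii) and (G1). By (iii), a query has the same answer in all worlds $\mathcal W_A$ for which $A$ includes the exits in its scope. We call this its \emph{common answer}.

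Choose $Q^*$ to minimize the common answer for $\tau(Q^*)$, and call the minimum $t$. From now on we use only sets $A$ that include the at most four exits in $N_{r^*+R}(Q^*)$. In all these worlds $\tau(Q^*)=t$. Let $\mathcal M=\mathcal M_t$.

For $\phi\in\mathcal M$, a \emph{common witness} is a candidate with at most two centers that is a witness for $\phi$ according to the common answer. Any three common witnesses involve at most six exits, so they are witnesses together in one good world. By (G3) they do not form a chain. Take a maximal chain of common witnesses and let $Q_\phi$ be its set of centers. Then $|Q_\phi|\le4$, and
\begin{equation}\label{eq:cover}
\text{all centers of common witnesses for $\phi$ lie in } N_{3R}(Q_\phi^+).
\end{equation}
Define $\val(\phi)$ to be the common answer for $F_\phi(Q_\phi)$.

\begin{lemma}\label{lem:val}
The map $\val$ on $\mathcal M$ has the following properties.
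\begin{enumerate}[label=(\alph*),nosep]
\item It gives the constants their values, and it commutes with a connective whenever the formula and its arguments are in $\mathcal M$.
\item If a line in $\mathcal M$ is a clause of $\Curve_n$, then its value is $1$.
\item If $L_j\in\mathcal M$ and $j<t$, then $\val(L_j)=1$.
\item $\val(L_t)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ be a small number that exceeds the number of exceptional shifts in Lemma~\ref{lem:gates}. Consider up to three formulas of $\mathcal M$, and a set $Q$ of at most $12$ vertices that contains their sets $Q_\phi$. Let $\Omega=N_{5R+\lambda}(Q^+)$. Work in a world $\mathcal W_A$ where $A$ includes the exits of $\Omega$. This needs at most $12+4=16$ exits.

The set $\Omega$ is clean. By (G3), a witness for one of our formulas $\phi$ with domain in $\Omega$ has at most two centers, so it is a common witness. By~\eqref{eq:cover}, all $\Omega$-sites of $\phi$ lie in $N_{3R}(Q_\phi^+)$. Lemma~\ref{lem:determine}(a) now gives
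\[ \val(\phi)=[\phi](\theta_{Q_\phi,4R})=[\phi](\theta_{Q,4R}+u)\qquad\text{for all }0\le u\le\lambda. \]
All these shifts are admissible, so Lemma~\ref{lem:gates} proves (a) and (b). Constants keep their values under every profile.

For (d), take $\phi=L_t$ and $Q=Q_\phi\cup Q^*$. By (G4), all sites of $\phi$ lie in $N_{3R}(Q^*\cup\{o\})$ as well. By Lemma~\ref{lem:determine}(a), $F_\phi(Q_\phi)=F_\phi(Q^*)=0$.

For (c), suppose that $\phi=L_j\in\mathcal M$ has value $0$. Work in a world $\mathcal W_A$ where $A$ includes the exits of $N_{r^*+R}(Q_\phi^+)$. A witness for $\phi$ with all its centers in $N_{r^*}(Q_\phi^+)$ is a common witness. By~\eqref{eq:cover}, $j\in K_{r^*}(Q_\phi)$. So the common answer for $\tau(Q_\phi)$ is at most $j$, and $j\ge t$ by the choice of $Q^*$.
\end{proof}

\subsection{The contradiction}

Give the light formulas outside $\mathcal M$ arbitrary values, and extend $\val$ to heavy formulas by applying their connectives. By Lemma~\ref{lem:val}(a), $\val$ respects $L_t$, the heavy lines, and the premises of these lines.

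We show by induction that $\val(L_j)=1$ for all $j\le t$. For a light line with $j<t$ we need this only if it is a premise of $L_t$ or of a heavy line. In that case it lies in $\mathcal M$ and Lemma~\ref{lem:val}(c) applies. A heavy line is not a clause, so it has value $1$ by Fact~\ref{fact:sound}. Finally, $L_t$ has value $1$ by Lemma~\ref{lem:val}(b) if it is a clause, and by Fact~\ref{fact:sound} otherwise. This contradicts Lemma~\ref{lem:val}(d). \qed

\section{The Locality Lemma}\label{sec:locality}

Throughout this section $P$ is a fixed balanced table. We first show that a formula rarely notices the addition of a whole generic copy. We then show that a ball can be moved into a generic copy at little cost. The main step grows that ball until it is the whole copy.

\subsection{Warm-up: adding whole copies}

\begin{lemma}\label{lem:whole}
Let $\chi$ be a fixed formula with $|\chi|\le s$, where $s\ge1$.
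\begin{enumerate}[label=(\alph*),nosep]
\item Given the soup, let $p$ be the probability that a new generic copy overlaps no soup copy and that adding it to the background changes the value of $\chi$. Then $p\le\sqrt s\,(\log n)^8/T$, except with negligible probability.
\item Take three new generic copies. Consider the event that they overlap neither one another nor any soup copy, and that the eight values of $\chi$ obtained by adding subsets of them have odd sum. Its probability is $O((\sqrt s/T)^3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $k$ new copies, with coins of their own, as part of a soup of $T+k$ copies. Once the copies are fixed, each variable is a constant or equals one coin. So the value of $\chi$ is a function $f$ of the coins, computed by a formula of size at most $s$. The copies are exchangeable. If the new copies overlap nothing, they do not affect which of the old copies are added.

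In (b), the restriction of $f$ to the last three coins has degree $3$. By symmetry we may instead leave three random coins free. A random restriction with parameter $3/(T+3)$ leaves exactly three coins free with constant probability, so Lemma~\ref{lem:fourier}(a) gives the bound.

For (a), let $k=\log n$. Two new copies overlap with probability $n^{-1+o(1)}$, even if one of them is fixed. So if $p\ge1/T$, then with probability at least $(p/2)^k$ all $k$ new copies have the stated property and are pairwise disjoint. With a further probability $2^{-k}$ their coins are $0$, and then $f$ is sensitive to each of the last $k$ coins. By symmetry and Lemma~\ref{lem:fourier}(b), this has overall probability at most $2(\sqrt s\,(\log n)^7/T)^k$. By Markov's inequality, the bound on $p$ fails with probability at most $2(4/\log n)^k$.
\end{proof}

\subsection{Preliminaries: moving a ball to a new copy}

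\begin{lemma}\label{lem:move}
Let $U$ be a region, and let $V$ be a ball of small radius at distance at least $3$ from $U\cup\{o\}$. Condition on the background and the view of $U$. For each view $\nu$ of $V$ with no wrong exit, the conditional probability of $\nu$ is at most $n^{o(1)}$ times the probability that the corresponding ball in a new generic copy has view $\nu$.
\end{lemma}

\begin{proof}
Given $P$, only the part of $U$ in the same copy as $V$ matters. The names in the view of $V$ belong to vertices that are not named in the view of $U$ and are different from $o$. So they are uniform and independent of everything else in both experiments. It remains to compare flags and coordinates, for which we use Fact~\ref{fact:ball}. We may assume that $\nu$ has positive conditional probability. It then has at most one flag equal to $1$.

Suppose that $V$ contains no exit. If it stores coordinates from one column, a generic copy has these values with probability at least $q^{-\sqrt B}$. If it stores flags, a generic copy has these values with probability at least $1/(2q^2)$, because $P$ is balanced. Both bounds are $n^{-o(1)}$.

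Suppose that $V$ contains $e_i$. This exit is not wrong in $\nu$, so a generic copy has the given $x_i$ and $f_i$ with probability at least $1/(qn)$. It suffices to show that each value of $x_i$ has conditional probability at most $n^{-1+o(1)}$. The coordinates in $U$ are determined by a small number of other addresses and a small number of columns. Given these, each remaining address is uniform on a slice, which has size $n^{1-o(1)}$.

In the special copy the flags reveal nothing more. In a generic copy they are determined by the chosen index $i'$, which is independent of the curve, and by whether $P(x_{i'})=v_{i'}$. Either this is already determined, or by balance both outcomes have probability at least $1/(2q)$. So conditioning on the flags costs at most a factor $2q$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:locality}}

We use induction on $\ell$, for worlds with any constant number of further copies. We may assume $|\phi|\ge1$. At level $0$, parts (a) and (c) are trivial. Part (b) follows from Lemma~\ref{lem:move}, since a generic copy occupies a given node with probability $1/n$. Now let $\ell\ge1$, $R=R_{\ell-1}$ and $k=k_\ell$.

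\medskip\noindent{\bf Part (a).} By induction all pieces of $\phi$ are tame, except with negligible probability. By~\eqref{eq:pieces} and Corollary~\ref{cor:chain} at level $\ell-1$, their witnesses contain a chain of length $w$ only with negligible probability. If there is no such chain, let $\mathcal C$ consist of $o$ and the centers of a maximal chain. Then $|\mathcal C|\le wR=k$, so $\phi$ is tame.

\medskip\noindent{\bf Parts (b) and (c): setup.} Let the candidate be $(Q,\rho)$. For (b) let $Q'=\{a\}$. For (c) let $Q'$ consist of three centers, and let $U$ be the domain with their three balls removed. Put $Q''=(Q\setminus Q')\cup\{o\}$. Probabilities below are conditional on the background and the view of $U$.

Being a witness depends only on the background and the views of the balls of the domain, and it excludes wrong exits. Apply Lemma~\ref{lem:move} to each ball around $Q'$ in turn. At the cost of a factor $n^{o(1)}$, we may assume that each vertex of $Q'$ lies in its own new generic copy. We add these copies to the world.

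Let $\Delta(r',r'')$ be the sum in~\eqref{eq:witness} with radius $r'$ at $Q'$ and radius $r''$ at $Q''$. We allow $r'=\infty$, which adds whole copies. Define the following events, for $\rho\le r\le2\rho$.
\begin{itemize}
\item $E_r$: the set $N_{3\rho}(Q'')\cup N_r(Q')$ is clean, and $\Delta(r',r'')=1$ for all $\rho\le r'\le r$ and $\rho\le r''\le2\rho$.
\item $E_\infty$: the union $\Omega$ of $N_{3\rho}(Q'')$ and the new copies is clean, and $\Delta(\infty,r'')=1$ for some $\rho\le r''\le2\rho$.
\end{itemize}
Let $p_r$ and $p_\infty$ be their probabilities. The events $E_r$ shrink as $r$ grows, and being a witness implies $E_{2\rho}$.

\medskip\noindent{\bf Bounding $p_\infty$.} Fix $r''$ and a subset $J''$ of $Q\setminus Q'$. Consider the terms of $\Delta(\infty,r'')$ with $J\setminus Q'=J''$. In each of them, a new copy is either present at all shifts or absent at all shifts. Substitute the patches around $J''\cup\{o\}$ as constants into the formula of Fact~\ref{fact:formula}. We obtain a single formula $\chi$, of size at most $n^{o(1)}|\phi|$, whose values on the background with subsets of the new copies added are these terms.

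The formula $\chi$ depends only on the view of $U$, which is independent of the soup. If $E_\infty$ holds, then for some $r''$ and $J''$ these values have odd sum. There are only a small number of choices for $r''$ and $J''$, so Lemma~\ref{lem:whole} gives
\begin{equation}\label{eq:pinf}
\begin{aligned}
p_\infty&\le n^{o(1)}\sigma(\phi) &&\text{in case (b), except with negligible probability;}\\
\E[p_\infty]&\le n^{o(1)}\sigma(\phi)^3 &&\text{in case (c).}
\end{aligned}
\end{equation}

\medskip\noindent{\bf Growing the balls.} Let $\rho\le r\le2\rho-4R$. Call a vertex of a new copy \emph{far} if its distance from $Q'$ exceeds $r+3R$. Let $Z_r$ be the event that some far vertex is a site of a piece of $\phi$, or has a patch that overlaps a soup copy or another patch of the world.

Condition further on the view of $N_{r+R}(Q')$, which determines $E_r$. A ball of radius at most $R$ around a far vertex is at distance at least $3$ from everything exposed. Apply part (b) at level $\ell-1$, and sum over candidates and pieces using~\eqref{eq:pieces}. A far site then exists with probability at most $n^{-\eta+o(1)}$. By Lemma~\ref{lem:move}, a far overlap has probability at most $n^{o(1)}T/n$. So $Z_r$ has conditional probability at most $n^{-\eta/2}$, except with negligible probability.

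We claim that if $\phi$ is tame, $E_{r+4R}$ holds and $Z_r$ does not, then $E_\infty$ holds. First, $\Omega$ is clean, since generic copies have no wrong exits. Next, the sites of the pieces lie in $k$ balls of radius $3R$, and each of these balls comes within $2\rho+R$ of at most one vertex of $Q''$. Since $\rho>8kR$, we can choose $r''\in[\rho,2\rho]$ so that no distance from such a site to a vertex of $Q''$ lies strictly between $r''-R$ and $r''+R$.

For $J\subseteq Q$, compare the profiles $\theta_{J,\vec r}$ with radii $(r+4R,r'')$ and $(\infty,r'')$. Both are admissible at level $\ell-1$. At a site outside the new copies they are equal, and have absolute value at least $R$. A site in a new copy is not far, so there both profiles are at least $R$ or both are $-\infty$. By Lemma~\ref{lem:determine}(a), every piece has the same value under the two profiles. Hence $\Delta(\infty,r'')=\Delta(r+4R,r'')=1$, which proves the claim.

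Part (a) is already proved at level $\ell$. So, except with negligible probability over the background and the view of $U$, and up to a negligible additive term,
\[ p_{r+4R}\le p_\infty+n^{-\eta/2}p_r . \]
As $4Rw\le\rho$, we can iterate this $w$ times starting from $r=\rho$. It follows that $p_{2\rho}\le2p_\infty$ up to a negligible term. Since $\sigma(\phi)\ge1/n$, negligible terms are absorbed, and~\eqref{eq:pinf} gives (b) and (c). \qed

\section{The Amalgamation Lemma}\label{sec:amalgam}

We prove Lemma~\ref{lem:amalgam}. We first enlarge the functions $\Phi_A$ by their values at randomly sampled addresses, which makes them nearly conditionally independent. We can then generate them one set at a time, and impose $P(x_i)=v_i$ for each $i$ separately. All subsets of $\F$ in this section have size at most $16$. Append $P_X(x_i)$ to the output of $\Phi_{\{i\}}$.

\subsection{Conditional independence}

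Let $K_j=\lceil n^{3\alpha\cdot17^{15-j}}\rceil$ for $0\le j\le15$, and $K_{16}=1$. For each $j\le15$, independently, choose a size uniformly from $\{0,\ldots,K_j-1\}$ and draw a \emph{pool} $\Sigma_j$ of that many independent uniform curves.

For $|A|=j$, let $\Psi_A$ list the values $\Phi_{C}(X,y)$ over all sets $C$ and all ways of choosing each $y_i$, $i\in C$, to be
\begin{itemize}[nosep]
\item $x_i$, which is allowed only if $i\in A$, or
\item $\gamma'(i)$ for a curve $\gamma'$ in one of the pools $\Sigma_j,\ldots,\Sigma_{15}$.
\end{itemize}
Thus $\Psi_A$ includes $\Phi_A(X,x_A)$, and it has at most $n^{\alpha+o(1)}K_j^{16}$ bits. This is at most $n^{-\alpha}K_{j-1}$ for $j\ge1$, and at most $n^{1/4}$ for $j=0$.

Entropy $\mathsf H$ and mutual information $\mathsf I$ are taken over $X$, with $\gamma$ and the pools fixed. Expectations are over $\gamma$ and the pools. Write $\Psi_{<A}=(\Psi_C)_{C\subsetneq A}$.

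\begin{lemma}\label{lem:indep}
Let $\emptyset\ne A\subseteq A'$. Let $Y$ list the $\Psi_C$ with $C\subseteq A'$, $|C|\le|A|$ and $C\ne A$. Then $\E\,\mathsf I(\Psi_A;Y\mid\Psi_{<A})\le n^{-\alpha}$.
\end{lemma}

\begin{proof}
Let $j=|A|$. The information depends on $\gamma$ only through $x_{A'}$, whose entries are independent and uniform. So its expectation is unchanged if, for $i\in A'\setminus A$, we replace $x_i$ by $\gamma'(i)$ for a new uniform curve $\gamma'$.

Let $\Psi^+$ denote the lists obtained after $\gamma'$ is added to $\Sigma_{j-1}$. This does not change $\Psi_A$. For each $C$ in the definition of $Y$, the set $C\cap A$ is a proper subset of $A$. So $\Psi^+_{C\cap A}$ may use $x_{C\cap A}$, the curve $\gamma'$, and every pool used by $\Psi_C$. It therefore contains $\Psi_C$. Hence $\Psi^+_{<A}$ determines both $Y$ and $\Psi_{<A}$, and the expected information is at most
\[ \E\,\mathsf H(\Psi_A\mid\Psi_{<A})-\E\,\mathsf H(\Psi_A\mid\Psi^+_{<A}). \]
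The average over the size of $\Sigma_{j-1}$ telescopes. It is at most the number of bits of $\Psi_A$ divided by $K_{j-1}$.
\end{proof}

\begin{lemma}\label{lem:free}
With probability $1-n^{-\Omega(1)}$ over $\gamma$, the pools and $\Psi_\emptyset$, we have $\Pr_X[P_X(x_i)=v_i\mid\Psi_\emptyset]\ge1/(2q)$ for all $i\in\F$.
\end{lemma}

\begin{proof}
The list $\Psi_\emptyset$ does not depend on $\gamma$. Fix the pools and a set $S\subseteq\F$ of size $B^2$. On any translate of $S^B$, the $\sqrt n$ entries of the table are independent and uniform. So the quantities $\mathsf I(P_X(x);\Psi_\emptyset)$ sum to at most $n^{1/4}$ over the translate. Averaging over translates shows that their mean over $x\in\F^B$ is at most $n^{-1/4}$. Each $x_i$ is uniform, so the claim follows from the inequalities of Pinsker and Markov and a union bound over $i$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:amalgam}}

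Draw $\gamma$ and the pools. Generate values $\psi_A$ for all sets $A$ in order of size. Draw each $\psi_A$ from the conditional distribution of $\Psi_A$ given $\Psi_{<A}=\psi_{<A}$, using fresh randomness. If the condition has probability zero, use an arbitrary fixed value.

Fix $A'$, and order its subsets by size. By the chain rule, the relative entropy of the true distribution of $(\Psi_A)_{A\subseteq A'}$ with respect to that of $(\psi_A)_{A\subseteq A'}$ is
\[ \sum_{\emptyset\neq A\subseteq A'}\mathsf I\big(\Psi_A;\ (\Psi_C)_{C\subseteq A'\text{ before }A}\ \big|\ \Psi_{<A}\big). \]
By Lemma~\ref{lem:indep} its expectation is at most $2^{16}n^{-\alpha}$. Say that $A'$ is \emph{realized} if some outcome $X$ has $(X,\gamma)\in\mathcal G$ and $\Psi_A=\psi_A$ for all $A\subseteq A'$. Values drawn from the true distribution are realized with probability at least $\Pr[\mathcal G]$. By Pinsker's inequality, $A'$ is realized in our process with probability $1-n^{-\Omega(1)}$.

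Now modify the process. If the event of Lemma~\ref{lem:free} fails for $\psi_\emptyset$, give up. Otherwise draw each $\psi_{\{i\}}$ conditioned on its entry for $P_X(x_i)$ being $v_i$, and draw the remaining values as before. For a fixed $A'$, this multiplies the probability of any outcome of $(\psi_A)_{A\subseteq A'}$ by at most $(2q)^{16}=n^{o(1)}$. There are $n^{o(1)}$ sets $A'$. So with positive probability the process does not give up and every $A'$ is realized.

Fix such a run, and let $X_{A'}$ be an outcome that realizes $A'$. Property (i) holds by definition, and (ii) holds by the conditioning. Property (iii) holds because both sides are the same entry of $\psi_A$. \qed

\section{Conclusion}

We have shown that Frege proofs over the usual connectives require size $N^{2+\varepsilon}$. Almost all of the loss in $\varepsilon$ comes from the growth of the pools in Section~\ref{sec:amalgam}, and a more economical amalgamation lemma would improve it. A natural target is the exponent $3$, which would match the De Morgan formula bound of~\cite{Has98}. Superpolynomial bounds will need a further idea, since our argument requires the number of heavy lines to be smaller than the entropy of the table.

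The choice of connectives enters only through Lemma~\ref{lem:whole}. With parity as a connective, a formula of linear size can be sensitive to every copy in the soup. It remains open to pass the quadratic bound for such languages, and to prove a superlinear bound on the number of lines of a Frege proof.

\appendix
\section{Fourier-analytic tools}

We use two known results. First, there is an absolute constant $C$ such that, if $f:\{0,1\}^m\to\{\pm1\}$ is computed by a formula over $\neg,\wedge,\vee$ of size at most $s\ge1$, then for all $j$
\begin{equation}\label{eq:tail}
\sum_{|S|\ge j}\widehat f(S)^2\le Ce^{-j/(C\sqrt s)}.
\end{equation}
This is shown in~\cite{Tal14}, using~\cite{Rei11}. Second, a Boolean function of real degree $d$ has sensitivity at most $2d^2$ at every point~\cite{NS94}. The argument for part (a) below follows~\cite{Tal17}.

\begin{lemma}\label{lem:fourier}
There is an absolute constant $C'$ such that the following hold for $f$ and $s$ as above.
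\begin{enumerate}[label=(\alph*),nosep]
\item Leave each variable free independently with probability $p$, and fix the others uniformly. For $d\ge1$, the restricted function has degree at least $d$ with probability at most $(C'p\sqrt s)^d$.
\item For large $n$, the sensitivity of $f$ at a uniform point exceeds $\sqrt s\,(\log n)^7$ with probability at most $2^{1-(\log n)^3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The expected Fourier weight of the restriction on sets of size $j$ is at most $p^j\sum_S\binom{|S|}{j}\widehat f(S)^2$. By~\eqref{eq:tail} this is $(O(p\sqrt s))^j$. The Fourier coefficients of a Boolean function of degree exactly $j\ge1$ are multiples of $2^{1-j}$, so its weight on sets of size $j$ is at least $4^{-j}$. Apply Markov's inequality and sum over $j\ge d$. The claim is trivial when $C'p\sqrt s\ge1$.

(b) Take a uniform point and free each coordinate with probability $p=1/(2C'\sqrt s)$. This gives a restriction as in (a). Suppose the point has sensitivity above $\sqrt s\,(\log n)^7$. Then with probability at least $1/2$, more than $2(\log n)^6$ of its sensitive coordinates are free, and the restriction has degree above $(\log n)^3$. By (a), that degree occurs with probability at most $2^{-(\log n)^3}$.
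\end{proof}

\end{document}
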